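\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}\newcommand{\ep}{\varepsilon}\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}\newcommand{\si}{\sigma}\newcommand{\te}{\theta}
\newcommand{\vt}{\vartheta}\newcommand{\vp}{\varphi}\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}\newcommand{\pd}{\partial}\newcommand{\I}{\mathrm i}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\tX}{\tilde X}
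\newcommand{\sG}{\mathsf G}\newcommand{\sa}{\mathsf a}\newcommand{\se}{\mathsf e}
\newcommand{\sn}{\mathsf n}\newcommand{\sfs}{\mathsf s}
\newcommand{\bt}{\mathbf t}\newcommand{\bF}{\mathbf F}\newcommand{\bM}{\mathbf M}
\newcommand{\jr}{\langle r\rangle}
\DeclareMathOperator{\Div}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Knotted steady Euler flows with compact support]{Existence of smooth knotted steady Euler flows\\ with compact support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every torus knot and every torus link is the core of the support of a $C^\infty$ compactly supported steady solution of the incompressible Euler equation in $\RR^3$. The velocity and the vorticity vanish outside a union of thin tubes, and each tube is filled by nested invariant tori. In particular, the knotted vortices proposed by Kelvin exist as smooth steady flows of finite energy. The proof shows that a thin swirling tube with a suitable profile behaves like a twisted elastic rod.
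\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A steady flow of an ideal fluid in $\RR^3$ consists of a velocity field $u$ and a pressure $P$ such that
\begin{equation}\label{Euler}
(u\cdot\nabla)u+\nabla P=0\,,\qquad \Div u=0\,.
\end{equation}
In terms of the Bernoulli function $\mathsf B:=P+\frac12|u|^2$, the first equation reads $u\times\curl u=\nabla\mathsf B$. A solid torus whose boundary is invariant under the vorticity $\curl u$ is called a \emph{vortex tube}.

In 1875 Kelvin~\cite{Ke} proposed that there are steady flows whose vorticity is confined to a thin knotted tube. His candidates were the curves that wind uniformly around a torus of revolution, that is, the torus knots and links. Enciso and Peralta-Salas~\cite{EP1,EP2} proved that steady flows can contain vortex lines and thin vortex tubes of any link type. Their solutions are Beltrami fields, so the vorticity is not confined to the tubes: it is supported in the whole space, and the energy is infinite. This cannot be avoided, because there are no nontrivial Beltrami flows of finite energy~\cite{Na,CC}.

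Smooth steady flows with compact support were discovered by Gavrilov~\cite{Ga}; see also~\cite{CLV}, the piecewise smooth solutions of~\cite{DEP} and the recent construction of Enciso and Fern\'andez~\cite{EF}. All these flows are axisymmetric, and Peralta-Salas and Slobodeanu~\cite{PS} have shown that the localization property behind Gavrilov's method forces axial symmetry in the analytic class. In another direction, smooth nonsymmetric steady flows with nested invariant tori have been found in toroidal domains~\cite{GLT,La}, and Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP2} have obtained them in domains of any knot type. These flows are held in place by a wall and are not shown to extend to $\RR^3$. Convex integration gives very flexible steady solutions~\cite{EPP1}, but they are only H\"older continuous. We know of no smooth steady flow of finite energy in the literature whose vorticity is supported in a knotted tube.

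In this paper we construct such flows for all the knot and link types that Kelvin proposed, with the fluid at rest outside the tubes. We write $\cT_\epsilon(\ga)$ for the set of points at distance less than $\epsilon$ from a curve $\ga$.

\begin{theorem}\label{T.main}
Fix a torus knot or torus link type and a number $0<\de<1$. There are a link $\ga_1\cup\dots\cup\ga_d$ of this type, a number $\epsilon>0$ smaller than $\de$ times its normal injectivity radius, and a solution $(u,P)\in C^\infty_c(\RR^3)$ of~\eqref{Euler} with the following properties:
\begin{enumerate}
\item The supports of $u$ and $\curl u$ coincide and consist of $d$ disjoint solid tori. The $i$-th one is a tubular neighborhood of $\ga_i$ that contains $\cT_{(1-\de)\epsilon}(\ga_i)$ and is contained in $\cT_{(1+\de)\epsilon}(\ga_i)$.
\item In the interior of each solid torus, the critical set of $\mathsf B$ is a core curve. The other level sets are nested tori, invariant under $u$ and $\curl u$, so each of them bounds a vortex tube.
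\item On each of these tori, $u$ is conjugate to a linear flow with Diophantine frequency ratio.
\end{enumerate}
\end{theorem}

For instance, there is a $C^\infty$ steady Euler flow whose support is a thin trefoil. The theorem says nothing about other knot types, and the restriction is inherent to our method. The core of the tube turns out to satisfy, up to small errors, the equilibrium equations of an isotropic Kirchhoff rod, and the knots formed by closed rods are exactly the torus knots~\cite{IS}. These are also the curves that move rigidly under the localized induction equation~\cite{Ki}.

Section~\ref{S.strategy} explains the plan of the proof. Section~\ref{S.tubes} introduces the equations on a reference tube and the curves that we use. In Section~\ref{S.straight} we prove a positivity estimate in a straight tube, and in Section~\ref{S.approx} we construct approximate solutions in curved tubes. The linearized equation is studied in Section~\ref{S.linear}, and Section~\ref{S.NM} contains a Nash--Moser theorem that corrects the approximate solutions. Theorem~\ref{T.main} is proved in Section~\ref{S.main}, and Section~\ref{S.MHD} records a consequence for plasma equilibria.

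\section{Strategy of the proof and guide to the paper}\label{S.strategy}

We look for $u$ as the image, under a volume-preserving embedding $X$, of a field $\sqrt\rho\,D$ on a reference solid torus. Here $D$ is a linear field with the same Diophantine rotation number on all the concentric tori, and the weight $\rho$ vanishes on the boundary. These are the coordinates of Hamada~\cite{Ha}. The field $u$ extends smoothly by zero if $\rho$ vanishes to infinite order.

Since nothing outside the tube can push on it, the force and the moment transmitted through its sections must balance by themselves. There are a twisting moment $M>0$ and a bending moment equal to $A$ times the curvature, so the knots that one can expect have size $A/M$. For the tube to be embedded, this length must be much larger than its radius. We achieve this with a weight that has a slowly decaying tail. If the pitch of the stream lines is of order $1$, the radius is $a\gg1$ and $\rho\approx r^{-4-\al}$ with $\al$ small, then $M\approx1$ and $A\approx a^{2-\al}$. The proof has three stages.

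\medskip\noindent{\bf Stage 1: Approximate solutions.} We take a family of torus knots close to a multiply covered circle. Around each of them we solve the equations to any order in $1/a$, after adding an external force $f$ that acts near the core. We also show that $f$ is given by the rod equations to leading order (Section~\ref{S.approx}).

\medskip\noindent{\bf Stage 2: Exact solutions of the forced problem.} The linearized equation is not elliptic and contains small divisors. Up to quadratic errors, however, its quadratic form only involves the derivative of the displacement along $D$ and its component normal to the tori, as in the energy principle of plasma physics~\cite{BFKK}. For our weight this form is positive except on long bending waves, which are controlled by $f$ (Sections~\ref{S.straight} and~\ref{S.linear}). The resulting estimate degenerates at the boundary together with $\rho$. To remove the weight we use analyticity in the angles and let $\rho$ vanish like $e^{-\log^2x}$, where $x$ measures the distance to the boundary. The loss is then small enough for a Nash--Moser iteration with an approximate inverse in the sense of Zehnder~\cite{Ze} (Section~\ref{S.NM}).

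\medskip\noindent{\bf Stage 3: Removal of the force.} A twisted circular rod buckles when the twist crosses a critical value~\cite{Mi}, and for a multiply covered circle the buckled rods are torus knots~\cite{IS}. Near this bifurcation, Brouwer's theorem gives a curve and a weight for which $f=0$ (Section~\ref{S.main}).

\medskip
Some ingredients have counterparts in recent work. In~\cite{EPP2} knots are also obtained by separating the sheets of a covering, the rotation number is also constant, and the linear theory also keeps the normal displacement as an unknown. There is no boundary condition in that paper, so one can restrict the solution to a thinner tube to make it embedded, which is not possible here. The function $e^{-\log^2x}$ appears in~\cite{EF}, in a different argument.

\section{Geometry of thin tubes}\label{S.tubes}

In this section we write the Euler equation on a reference tube and introduce the parameters of the construction. We fix coprime integers $q>p\geq1$ and a small absolute constant $\al\in(0,\frac1{30})$. The large parameter is a number $\iota\in\mathbb N+\frac{\sqrt5-1}2$.

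\subsection{The equations on a reference tube}

Let $\cD:=\{y\in\RR^2:|y|<a\}\times\RR/\ell\ZZ$, with coordinates $(y,s)$ and polar coordinates $(r,\te)$ in the disk. We set
\[
\psi:=\tfrac12r^2,\qquad x:=1-r^2/a^2,\qquad \jr:=(1+r^2)^{1/2},\qquad t:=2\pi s/\ell\,,
\]
and define the vector field $D$ and the constant $\tau$ by
\[
D:=\frac{2\pi}\ell(\iota\,\pd_\te+\pd_t)=(1-\tau)\pd_\te+\pd_s\,.
\]
It acts on tensors as the Lie derivative. The \emph{mean} $\bar F$ of a tensor is its average under the translations of the angles $(\te,t)$. Since $|\iota m+n|\geq 1/(3|m|)$ for integers $m\neq0$ and $n$, the operator $D^{-1}$ is defined on tensors of zero mean and is a Fourier multiplier of polynomial growth. A subscript $T$ denotes the part of a tensor that involves neither $d\psi$ nor $\pd_\psi$, which we call tangential.

Let $\rho(\psi)$ be positive in $\cD$ and zero on the boundary, and put $b:=\pd_\psi\log\rho$. Suppose that an embedding $X:\cD\to\RR^3$ and a function $\varpi$ satisfy
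\begin{equation}\label{Lagr}
D^2X\cdot dX+d\varpi+b\varpi\,d\psi=0\,,\qquad \det\nabla X=1\,.
\end{equation}
As $D$ preserves the volume and the function $\rho$, the formulas
\begin{equation}\label{uP}
u\circ X:=\sqrt\rho\,DX\,,\qquad P\circ X:=\rho\,\varpi
\end{equation}
then define a solution of~\eqref{Euler} in $X(\cD)$.

\subsection{The straight tube}

With $\vt:=\te+\tau s$, the (nonperiodic) map $X_0:=(r\cos\vt,r\sin\vt,s)$ and the function $\varpi_0:=-\rho^{-1}\int_r^a\rho r\,dr$ solve~\eqref{Lagr} for any $\rho$. Until Section~\ref{S.NM} we use the weight
\[
\rho_0:=(c+r^2)^{-2-\al/2}\,x\,,\qquad \be:=-\frac{r\pd_r\rho_0}{\rho_0}=\frac{(4+\al)r^2}{c+r^2}+\be_1\,,\qquad\be_1:=\frac{2r^2}{a^2-r^2}\,.
\]
The tension and the twisting moment of the straight tube are
\[
T:=2\pi\int_0^a\rho_0\,(1-\tfrac12r^2)\,r\,dr\,,\qquad M:=2\pi\int_0^a\rho_0r^3\,dr\,.
\]
As a $C^1$ function of $c$ near $\al$, we have $T=\frac{2\pi}{2+\al}c^{-1-\al/2}(1-c/\al)+O(a^{-\al})$. For large $a$ we can therefore prescribe any tension $|T|\leq1/a$. This determines $c=\al+O(a^{-\al})$ as a continuous function of $(a,T)$, uniformly Lipschitz in $T$. Then $M$ tends to a constant $M_*>0$ as $a\to\infty$, and
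\begin{equation}\label{beta}
\frac{\be(1+r^2)}{r^2}\geq4+\al+\frac2{1+r^2}+\be_1\,,\qquad\quad \be\geq4+\frac\al2\quad\text{for }r\geq3\,.
\end{equation}

The bending stiffness will involve the constant
\[
A_*:=\pi\int_0^1\Big(2I_1-\frac{I_1^2}{I}\Big)r\,dr\,,\qquad I(r):=r^{-\al}(1-r^2)\,,\quad I_1(r):=\int_r^1\frac{I(z)}z\,dz\,.
\]
It is positive. Indeed, $I_1=\int_r^1|I'(z)|\log(z/r)\,dz$, so $I_1^2/I\leq\int_r^1|I'(z)|\log^2(z/r)\,dz$ by the Cauchy--Schwarz inequality. Integrating in $r$ first, we get $A_*\geq\frac\pi4\int_0^1z^2|I'(z)|\,dz$.

\subsection{The core curves}

Set $n_*:=q/p$ and $\Om_*:=(n_*^2-1)^{1/2}$. Define $a_0$ by $A_*a_0^{2-\al}\Om_*=M_*\iota/p$, and let
\[
\ep:=a_0^{-1/2},\qquad n_0:=a_0^{1-3\al},\qquad n_1:=a_0^{1-2\al}.
\]
For functions $F=\sum F_ne^{\I n\vp}$ of $\vp\in\RR/2\pi p\ZZ$ we use the algebra norm
\[
\|F\|_*:=\sum(1+|n|/n_0)^{N_1}|F_n|\,,
\]
where $N_1$ is a large integer that will be fixed in Section~\ref{S.NM}. We consider pairs $h=(h_1,h_2)$ of real trigonometric polynomials with frequencies $n\in n_*\ZZ$, $0<|n|\leq n_1$, such that $h_1$ is odd, $h_2$ is even, and the coefficient of $\cos n_*\vp$ in $h_2$ is $1$. An example is
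\[
h_*:=\big(-\Om_*n_*^{-1}\sin n_*\vp,\ \cos n_*\vp\big)\,.
\]
Our parameters are the triples $(\hat T,\Om,h)$ in the compact convex set
\[
\cP:=\big\{|\hat T|\leq C_1\,,\ \ |\Om-\Om_*|+\|h'''-h_*'''\|_*\leq\de_0\big\}\,,
\]
where $\de_0$ is small and $C_1$ is large, both independent of $\iota$. They determine
\[
\hat\tau:=\ep^2\,\overline{h_2h_1'}\,,\quad R:=\frac\iota p+\hat\tau\,,\quad \ell:=2\pi pR\,,\quad a:=a_0\Big(\frac{\Om_*}\Om\Big)^{\frac1{2-\al}},\quad T:=\frac{A_*a^{2-\al}}{R^2}\hat T\,.
\]
Thus $\tau=\hat\tau/R$. We write $s=R\vp$ and $\ka:=1/R\approx a^{\al-2}$.

Identify the horizontal plane with $\mathbb C$, and let $\ga(s)$ be the curve with unit tangent
\[
\bt:=\big(\I\sqrt{1-\ep^2h_2^2}\;e^{\I(\vp+\ep h_1)},\ \ep h_2\big)\,.
\]
The shift $\vp\mapsto\vp+2\pi/n_*$ rotates $\bt$ by the angle $2\pi p/q$, and $h_2$ has zero mean, so $\ga$ is closed. We center it so that this shift corresponds to the rotation about the vertical axis, and $\vp\mapsto-\vp$ to the half-turn about the first axis. The unit normal $(-e^{\I(\vp+\ep h_1)},0)$ twists at the rate $\ep h_2(1+\ep h_1')$ with respect to $\vp$. Rotating it by an odd angle, we obtain a positive orthonormal frame $(e_1,e_2,\bt)$ with constant twist $\pd_se_1\cdot e_2=\tau$. Identifying the normal plane with $\mathbb C$ through this frame, the curvature vector is $\ka\,\mathsf k$ with
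\begin{equation}\label{k}
\mathsf k=1+\ep\big(h_1'+\I h_2'+\I\,\pd_\vp^{-1}h_2\big)+O(\ep^2)\,.
\end{equation}
The error and its first two derivatives are measured in $\|\cdot\|_*$. The two symmetries of $\ga$ act on $\cD$ by $s\mapsto s+\ell/q$ and $(\te,s)\mapsto(-\te,-s)$. Every construction below commutes with them.

\begin{lemma}\label{L.knot}
Fix $d\geq1$. If $\de_0$ is small and $\iota$ is large, the $d$ curves obtained by rotating $\ga$ about the vertical axis through the angles $2\pi j/(dq)$, $0\leq j<d$, form a $(dp,dq)$ torus link or its mirror image. Its normal injectivity radius is at least a constant times $\ep R$, and $\ep R/a\to\infty$.
\end{lemma}

\begin{proof}
Integrating $\bt$, the distance of $\ga$ to the vertical axis is $R(1+\ep\varrho+O(\ep^2))$, where $\varrho''+\varrho=-h_1'$. Its height is $\ep R\,\pd_\vp^{-1}h_2$ and its azimuth is $\phi=\vp+O(\ep)$. In the meridian half-plane of azimuth $\phi$, the curve is thus at the point
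\[
(R,0)+\ep R\,\big[(-\Om_*^{-1}\cos n_*\phi,\ n_*^{-1}\sin n_*\phi)+O(\de_0+\ep)\big]\,,
\]
with the error measured in $C^1$. Without the error, the $dp$ strands lie on an ellipse at equally spaced phases, and each curve goes $q$ times around the ellipse.
\end{proof}

Finally we introduce the auxiliary force. Fix a smooth function $\chi_0(\psi)\geq0$, not identically zero and supported in $1<r<2$. For $f:\RR/\ell\ZZ\to\RR^2$, define a function near $\ga$ by $\Phi_f(\ga(s)+z_1e_1+z_2e_2):=z\cdot f(s)$. For $U=(X,\varpi,f)$ we set $\Lambda:=\chi_0\,\Phi_f(X)$ and
\begin{equation}\label{forced}
\cE:=D^2X\cdot dX+d\varpi+(b\varpi-\Lambda)\,d\psi\,,\qquad \cJ:=\det\nabla X-1\,.
\end{equation}
We call $E(U):=(\cE,\cJ)$ the residual of $U$. Our goal is to achieve $E(U)=0$ and $f=0$.

In what follows $\iota$ is large and all estimates are uniform on $\cP$. The constants in $\lesssim$ and $O(\cdot)$ depend neither on $\iota$ nor on $C_1$, since $|T|\leq1/a$ is all we use about $T$ until Proposition~\ref{P.rod}.

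\section{Estimates for the second variation in a straight tube}\label{S.straight}

In this section we prove the positivity estimate on which the construction rests. For a complex vector field $\eta$ on $\cD$ we always write
\[
w:=D\eta\,,\qquad \nu:=d\psi(\eta)\,,\qquad \|\eta\|^2:=\int_{\cD}\rho\,\big(|w|^2+|b||\nu|^2\big)\,.
\]
Let $\cH$ be the Hilbert space of divergence-free fields of zero mean with finite norm, understood as formal Fourier series in the angles. No boundary condition is imposed. Here $\rho=\rho_0$, so $|b|=\be/r^2$. We will see in Section~\ref{S.linear} that the linearization of~\eqref{Lagr} at $X_0$ corresponds to the form
\[
\cB_0(\eta):=\int_{\cD}\rho_0\,\big(|w(X_0)|^2+4\Real\big(\bar\nu\,d\vt(w)\big)+|b||\nu|^2\big)\,.
\]
(In this section bars denote complex conjugates.)

The form is diagonal in the modes $e^{\I(m\vt+ks)}$. On such a mode $D=\I K$, where $K:=m+k\neq0$. Write $\nu=r\xi(r)$, and let $(w_r,w_\vt,w_s)$ be the cylindrical components of $w$. Then
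\begin{equation}\label{div}
w_r=\I K\xi\,,\qquad K(r\xi)'+mw_\vt+krw_s=0\,.
\end{equation}
Although $d\vt$ is singular on the axis, $\cB_0$ is bounded on $\cH$:

\begin{lemma}\label{L.axis}
If $F(\psi)$ is real and supported in $r\leq4$, then
\[
\Big|\Real\int F\,\bar\nu\,d\vt(w)\Big|\lesssim\|F\|_{C^1}\int_{r\leq4}\big(|w|^2+|\nu|^2\big)\,.
\]
\end{lemma}

\begin{proof}
For $m\neq0$, \eqref{div} and an integration by parts give
\[
\Real\int F\bar\xi w_\vt\,r\,dr=\frac K{2m}\int \pd_\psi F\,|r\xi|^2r\,dr-\frac km\Real\int F\,r\bar\xi w_s\,r\,dr\,.
\]
We conclude using $|K\xi|=|w_r|$ and $|k/m|\leq|K|+1$. For $m=0$ we have $r\xi=-\int_0^rrw_s\,dr$, so $\xi$ is controlled by $w_s$ in $L^2(r\,dr)$.
\end{proof}

Let $\{f_j\}$ be a real orthonormal basis, in $L^2(ds)$, of the $\RR^2$-valued functions with frequencies $|n|\leq n_0$ in $\vp$, and set $L^0_j\eta:=\int\rho_0\chi_0\,(y\cdot f_j)\,\nu$. We split $\eta=\eta^\sharp+\eta^\flat$, where $\eta^\flat$ contains the modes $m=\pm1$, and we let $\|\eta\|_\flat$ be the norm $\|\eta\|$ with the additional factor $\jr^2/a^2$ in the integrand.

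\begin{proposition}\label{P.straight}
For all $\eta\in\cH$,
\[
\cB_0(\eta)+\tfrac12\sum_j|L_j^0\eta|^2\gtrsim\|\eta^\sharp\|^2+a^{-9\al}\|\eta^\flat\|_\flat^2\,.
\]
\end{proposition}

\begin{proof}
We treat one mode at a time and omit the factor $2\pi\ell$. Put $H:=m^2+k^2r^2$, and let $Y$ be the component of $(w_\vt+2\xi,w_s)$ orthogonal to $(m,kr)$. By~\eqref{div},
\begin{gather}
\cB_0=\int_0^a\rho_0\Big[\frac{|K(r\xi)'-2m\xi|^2}H+|Y|^2+(K^2+\be-4)|\xi|^2\Big]r\,dr\,,\label{B0}\\
|w|^2\lesssim\frac{K^2}H\big(r^2|\xi'|^2+|\xi|^2\big)+|Y|^2+\Big(K^2+\frac{k^2r^2}H\Big)|\xi|^2.\label{wbound}
\end{gather}
Given a real function $j(r)$, we add $\int_0^a(\rho_0jKr^2|\xi|^2)'\,dr$ to~\eqref{B0}. For our choices of $j$ this integral vanishes, because $\|\eta\|<\infty$ implies that $\rho_0|\xi|^2\to0$ at $r=a$ and that $r\xi\to0$ (and $\xi\to0$ if $m=0$) at $r=0$. We get $\cB_0=\cS+\int\rho_0Q|\xi|^2r\,dr$, where
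\begin{align*}
\cS&:=\int_0^a\rho_0\big[H^{-1}|K(r\xi)'+(jH-2m)\xi|^2+|Y|^2\big]\,r\,dr\,,\\
Q&:=K^2-4+\be(1-Kj)+4mj+Krj'-j^2H\,.
\end{align*}

\smallskip\noindent\emph{Case 1: $|m|\neq1$.} We take $j=(m-k)/H$, which gives Newcomb's form of the energy~\cite{Ne}. The first term of $\cS$ becomes $K^2r^2|\xi'|^2/H$, and
\[
Q=K^2\Big(1-\frac1H\Big)+\frac{k^2r^2}H\Big[\frac{\be(1+r^2)}{r^2}-4-\frac{2(m^2-k^2)}H\Big]\,.
\]
If $m=0$, then $Q\geq k^2+r^{-2}+\al+\be_1$ by~\eqref{beta}, and~\eqref{wbound} gives $\cB_0\gtrsim\|\eta\|^2$. If $|m|\geq2$, then $k^2r^2/H\lesssim K^2+\be$, so it is enough to control $\int\rho_0(K^2+\be)|\xi|^2r\,dr$ and $\cS$. When $k^2\geq m^2/2$ we have $2(m^2-k^2)/H\leq2/(1+r^2)$, and~\eqref{beta} gives $Q\gtrsim K^2+\be$. When $z:=|k/m|<2^{-1/2}$, the negative term of $Q$ is at most $(1-z^2)/2\leq2.92\,(1-z)^2$ in absolute value, while $K^2(1-1/H)\geq3(1-z)^2$. Hence $Q\gtrsim K^2\gtrsim1$, and then~\eqref{B0} controls the term $\be|\xi|^2$.

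\smallskip
By conjugation, only $m=1$ remains. Let $\tilde\rho$ be a comparison weight, $\tilde\be:=-r\tilde\rho'/\tilde\rho$, and let $S$ be the solution of $(\tilde\rho r^2S)'=\tilde\rho r(2-r^2)$ with $S(0)=1$. We take $j=(1-k)/\Delta$ with $\Delta:=1+k^2(S-1)$. Using $rS'=2-r^2+(\tilde\be-2)S$, we find
\begin{gather}
Q=\frac{k^4\tilde\be S^2-k^4(4-K^2)(S-1)^2+2k^3(1-k)r^2}{\Delta^2}+(\be-\tilde\be)\frac{k^2S}\Delta\,,\label{Q1}\\
K(r\xi)'+(jH-2)\xi=Kr\xi'+\frac{(1-k)k^2(1+r^2-S)}\Delta\,\xi=:Kr\mu\,(\xi/\mu)'\,.\label{mu}
\end{gather}
The last identity defines a positive function $\mu$ with $\mu(0)=1$, and we set $\hat\xi:=\xi/\mu$.

In Cases 2 and 3 we take $\tilde\rho=(\al+r^2)^{-2-\al/2}$, for which $S=1+r^2/\al$ and $\be-\tilde\be=\be_1+O(a^{-\al}r^2\jr^{-4})$. With $z:=k^2r^2/\al$, \eqref{Q1} becomes
\begin{equation}\label{Q2}
Q=\frac{z\,[(4-\al)k^2+2\al k+(\al+K^2)z]}{(1+z)^2}+(\be-\tilde\be)\frac{k^2+z}{1+z}\,.
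\end{equation}

\smallskip\noindent\emph{Case 2: $m=1$ and $|k|\geq\al$.} Here $(4-\al)k^2+2\al k\geq k^2$, so $Q\gtrsim(1+k^2)\min(z,1)+\be_1$. By~\eqref{mu}, $\cB_0$ also controls $K^2r^2|\xi'|^2/H$. Hardy's inequality on $\{z\leq1\}$ then controls $K^2|\xi|^2$, and~\eqref{wbound} gives $\cB_0\gtrsim\|\eta\|^2$.

\smallskip
In the two remaining cases $j^2H\lesssim1$ and $K\approx1$, so
\begin{equation}\label{flat}
\|\eta\|_\flat^2\lesssim\cS+a^{-2}\int_0^a\rho_0\jr^2(1+\be_1)|\xi|^2r\,dr\,.
\end{equation}

\smallskip\noindent\emph{Case 3: $m=1$ and $C_0/a\leq|k|\leq\al$}, where $C_0$ is a large constant. In this case we display the dependence of the constants on $\al$. Let $r_*:=\sqrt\al/|k|\in[2,a/2]$, so that $z=r^2/r_*^2$ and $1\leq\mu\leq2$ on $[0,r_*]$. By~\eqref{Q2}, $Q\geq(1+\be_1)/C$ for $r\geq r_*/2$, and $Q\geq-2|k|^3r^2-C_\al a^{-\al}k^2$ for $r\leq r_*/2$. The positive terms of $\cB_0$ thus control
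\[
\mathsf D:=\int_0^{r_*}\rho_0r^3|\hat\xi'|^2dr+\int_{r_*/2}^{r_*}\rho_0r|\hat\xi|^2dr\,.
\]
By the Cauchy--Schwarz inequality, $|\hat\xi|^2\leq C(r_*^{2+\al}+\al^2r^{-2})\mathsf D$ on $(0,r_*]$. Using Hardy's inequality near $r=0$ for the second bound, we obtain
\[
\int_0^{r_*}\rho_0r^3|\xi|^2dr\leq\frac C\al\, r_*^{2+\al}\mathsf D\,,\qquad\int_0^{r_*}\rho_0r|\xi|^2dr\leq C_\al r_*^{2+\al}\mathsf D\,.
\]
The negative terms are therefore at most $(C|k|^{1-\al}+C_\al C_0^{-\al})\mathsf D$. They are absorbed if we fix $\al$ small and then $C_0$ large. By~\eqref{flat}, $\|\eta\|_\flat^2\lesssim a^\al\cB_0$.

\smallskip\noindent\emph{Case 4: $m=1$ and $|k|\leq C_0/a$.} Let $\tilde\rho$ be the weight $\rho_0$ with tension $T=0$. Then $\be-\tilde\be=O(|T|\jr^{-2})$ and
\[
S=(\tilde\rho r^2)^{-1}\int_r^a\tilde\rho r(r^2-2)\,dr\,.
\]
Hence $0\leq S\lesssim\jr^2$, $S\approx a^2$ on $[a/4,a/2]$, and $\Delta\approx\mu\approx H\approx1$. Since $4-K^2\leq3.5$ and $\tilde\be\geq4$ for $r\geq3$, \eqref{Q1} gives
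\[
Q\geq k^4S^2/C-C\big(|k|^3+|T|k^2\big)\jr^2\,.
\]
Let $\phi^2$ be either the average of $|\xi|^2$ on $[a/4,a/2]$ or the number $|\int\rho_0\chi_0r^3\xi\,dr|^2$. We have $\cS\gtrsim\int\rho_0r^3|\hat\xi'|^2dr$, so in both cases
\begin{equation}\label{Poinc}
\int_0^a\rho_0\jr^2(1+\be_1)|\xi|^2r\,dr\lesssim\phi^2+a^{2+\al}\cS\,.
\end{equation}
On $[0,a/2]$ this follows as in Case 3. On $[a/2,a]$ one uses that $\rho_0(1+\be_1)\lesssim-r\rho_0'$ and integrates by parts.

The negative terms of $\cB_0$ are thus $O(k^2a^{-1})(\phi^2+a^{2+\al}\cS)$, and the coefficient of $\cS$ tends to zero. If $|k|\geq n_0/(2R)\approx a^{-1-2\al}$, we make the first choice of $\phi$. The term $k^4S^2$ contributes a multiple of $k^4a^{2-\al}\phi^2$, which absorbs $k^2a^{-1}\phi^2$ and is $\gtrsim a^{-2-9\al}\phi^2$. If $|k|\leq n_0/(2R)$, we make the second choice, for which $\sum|L_j^0\eta|^2\approx\phi^2$. In both situations \eqref{flat} and~\eqref{Poinc} give the claim.
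\end{proof}

\section{Approximate solutions in thin tubes}\label{S.approx}

In this section we solve $E(U)=0$, with the weight $\rho_0$, up to an arbitrary power of $1/a$, and we compute the force $f$ to leading order. The $s$-derivatives are small, so we will only have to solve equations on a section of the tube.

\subsection{The ansatz}

It is convenient to let the reference field vary and to straighten it afterwards. We set
\[
\tX:=\ga+(y_1+v_1)e_1+(y_2+v_2)e_2+v_3\bt\,,\qquad V:=\frac{(1-\tau+\mu)\pd_\te+\pd_s}{1+\la}\,,\qquad\tilde\varpi:=\varpi_0+\Pi\,,
\]
where $\la,\mu$ are functions of $(r,s)$ with zero mean and $\Pi=0$ on $\pd\cD$. The unknown is $W:=(v,\Pi,\la,\mu,f)$, and the residuals are
\[
\tilde\cE:=V^2\tX\cdot d\tX+d\tilde\varpi+(b\tilde\varpi-\Lambda)\,d\psi\,,\qquad\tilde\cJ:=\det\nabla\tX-1-\la\,.
\]
Here $\Lambda$ stands for the Taylor polynomial of $\chi_0\Phi_f(\tX)$, in $v$ and the curvature, of a degree as high as needed. Both are $O(\ka)$ on the support of $\chi_0$, so the remainder is an arbitrarily high power of $\ka$. The leading term is $\chi_0\,y\cdot f$.

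Denote the average in $\te$ by $\langle\cdot\rangle_\te$. Since $V$ commutes with $\pd_\te$,
\begin{equation}\label{Noether}
\langle\tilde\cE(\pd_\te)\rangle_\te=V\mathcal G_1\,,\qquad\langle\tilde\cE(V)\rangle_\te=V\mathcal G_2\,,
\end{equation}
where $\mathcal G_1$ and $\mathcal G_2$ are the functions $\langle V\tX\cdot\tX_\te\rangle_\te$ and $\langle\frac12|V\tX|^2+\tilde\varpi\rangle_\te$ minus their means. It is therefore enough to make
\[
\cR(W):=\big(\tilde\cE-\langle\tilde\cE_T\rangle_\te,\ \tilde\cJ,\ \mathcal G_1,\ \mathcal G_2\big)
\]
small.

Let $F=\sum F_n(y)e^{\I n\vp}$ be smooth on $\overline\cD$ and a trigonometric polynomial in $\te$ of degree $O(1)$. We write $F\in S^l$ if, for all $i,j\geq0$,
\[
\sum_n\mathsf w_j(n)\sup_y\jr^{i-l}|\nabla_y^iF_n|\leq C_{ij}\,,
\]
where $\mathsf w_j(0):=1$ and $\mathsf w_j(n):=\ep^{-1}(1+|n|)^2(1+|n|/n_0)^{N_1}(1+|n|/n_1)^j$ for $n\neq0$. Note that the part of $F$ that oscillates in $s$ is then smaller by a factor $\ep$. The weights are submultiplicative, so $S^lS^{l'}\subset S^{l+l'}$. Moreover $\mathsf k\in S^0$, and $\pd_sS^l$ and $\tau S^l$ are contained in $a^{-1-\al}S^l\subset a^{-\al}S^{l-1}$.

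We call a tensor odd or even according to the parity of the $\te$-frequencies of its polar components. For instance, the curvature vector and $f$ are odd. We write $F\in S^l(\de_1,\de_2)$ if its odd part is in $\de_1\ka S^{l+1}$ and its even part is in $\de_2\ka^2S^{l+2}$. We say that $W$ has \emph{size} $(\de_1,\de_2)$ if $v,\Pi,\la,\mu$ belong to these classes with $l=1,2,0,0$ respectively and $f\in\de_1\ka S^0$. For the four components of $\cR$ we use $l=1,0,2,2$.

\subsection{The linear problem on a section}

Let $\cL$ be the derivative of $\cR$ at $W=0$, with the curvature, $\tau$ and the $s$-derivatives of $W$ set to zero.

\begin{lemma}\label{L.section}
Let $(F,F_0,G_1,G_2)$ have size $(\de_1,\de_2)$. Assume that $\langle F_T\rangle_\te=0$, that $G_1,G_2$ are functions of $(r,s)$ of zero mean, and that $G_1=0$ on the axis. Then $\cL W=(F,F_0,G_1,G_2)$ has a solution of size $(\de_1,\de_2)$ that depends linearly on the data.
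\end{lemma}

\begin{proof}
We solve for each mode $e^{\I(m\te+n\vp)}$, normalized so that $F$ has order $l=2$ in $r$ if $m$ is odd and order $l=3$ if $m$ is even. We use orthonormal polar components and write $\xi:=v_r$. Subtracting from $v$ the field $y\int_0^1F_0(zy)z\,dz$, we may assume that $F_0=0$ when proving estimates.

Let $m\neq0$, and include the term $r\chi_0\,y\cdot f$ in $F_r$. The equations are $-m^2v_3=F_s$ and
\begin{gather*}
(r\xi)'+\I mv_\te=rF_0\,,\qquad -m^2v_\te+\I m\xi+\I m\Pi/r=F_\te\,,\\
-(m^2+1)\xi-2\I mv_\te-r\xi'+(\rho_0\Pi)'/\rho_0=F_r\,.
\end{gather*}
Eliminating $v_\te$ gives
\begin{equation}\label{sys}
\Pi=r^2\xi'+\frac{rF_\te}{\I m}-r^2F_0\,,\qquad\frac{(\rho_0r\Pi)'}{\rho_0r}=(m^2-1)\xi+F_r+\frac{F_\te}{\I m}+rF_0\,.
\end{equation}
For $F_0=0$ this is the scalar equation
\begin{equation}\label{scalar}
\frac{(\rho_0r^3\xi')'}{\rho_0r}-(m^2-1)\xi=F_1:=\frac{\I r}{m\rho_0}\curl_y(\rho_0F)\,,\qquad|F_1|\lesssim(1+\be)\jr^l.
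\end{equation}
If $|m|\geq2$ we take the variational solution. By~\eqref{beta}, a large multiple of $C+r^l$ is a supersolution, so $|\xi|\lesssim\jr^l$. If $|m|=1$ we choose $f$ so that $\int_0^a\rho_0rF_1\,dr=0$, and set $\xi(0)=0$ and $\rho_0r^3\xi'=-\int_r^a\rho_0rF_1\,dr$. Since $\int_r^a\rho_0(1+\be)r^3dr\lesssim\rho_0\jr^4$, we get $f=O(1)$ and $|\xi|\lesssim\jr^2$.

We now bound the derivatives. Near the axis, \eqref{scalar} says that the stream function $\phi=r\xi e^{\I m\te}\in H^1$ solves the elliptic equation $\Div(\rho_0\nabla\phi)-b\rho_0\phi=\frac\I m\curl_y(\rho_0F)$, so $v$ and $\Pi$ are smooth with uniform bounds. For $1\leq r\leq a/2$ we rescale~\eqref{scalar} on dyadic intervals. For $r\geq a/2$ we integrate the second equation in~\eqref{sys} from the boundary, where $\rho_0\Pi=0$. The operator $G\mapsto x^{-1}\int_0^xxG\,dx$ gains one derivative and produces functions that vanish at $x=0$, so we can bootstrap in~\eqref{sys}, and $\Pi=0$ on the boundary.

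Let $m=0$. We take $v_\te=v_3=0$. If $n=0$, we set $\xi=\la=\mu=0$ and $\Pi=-\rho_0^{-1}\int_r^a\rho_0F_r\,dr$. If $n\neq0$, the equations are
\begin{align*}
(r\xi)'&=r\la\,,&-(r\xi)'-2r(\mu-\la)+(\rho_0\Pi)'/\rho_0&=F_r\,,\\
2r\xi+r^2(\mu-\la)&=G_1\,,&r\xi+r^2(\mu-\la)-\la+\Pi&=G_2\,.
\end{align*}
Three of them give $\la,\mu,\Pi$ in terms of $\xi$, and the remaining one becomes
\[
\frac{(\rho_0r\xi')'}{\rho_0r}-Q\xi=F_1:=F_r+\frac{2G_1}r+\frac{(\rho_0(G_1-G_2))'}{\rho_0}\,,\qquad Q:=\be-4+\frac{1+\be}{r^2}\,.
\]
By~\eqref{beta}, $Q\geq\al+r^{-2}+\be_1$. So there is a variational solution, and comparison with $C+r^3$ gives $|\xi|\lesssim\jr^3$. As before, $v$ is smooth up to the axis and the boundary, with uniform bounds on bounded sets. With $Z:=r\pd_r$, the equation reads
\[
A_2Z^2\xi-A_1Z\xi-\xi=F_1/Q\,,\qquad A_2:=(r^2Q)^{-1},\quad A_1:=\be A_2\,.
\]
For $r\geq1$ we have $A_1,A_2\in S^{-2}$ and $F_1/Q\in S^3$. Hence $\xi_j:=r^{-3}Z^j\xi$ solves an equation of the same form, whose zero-order coefficient is $-1+O(r^{-2})$ and whose right side is bounded by induction on $j$. At $r=a$ we have $A_2=0$, and the coefficient of $Z\xi_j$ is $jZA_2-A_1<0$. The maximum principle on $[r_j,a]$, with $r_j$ a large constant, bounds $\xi_j$. Thus $v\in S^3$, $\la,\mu\in S^2$ and $\Pi\in S^4$. Finally, $(\rho_0\Pi)'/\rho_0$ is bounded, so $\Pi=0$ on the boundary.
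\end{proof}

Let $W_1$ be the solution, given by the lemma, that cancels the terms of $\cR(0)$ which are linear in the curvature and contain neither $\tau$ nor $s$-derivatives.

\begin{proposition}\label{P.approx}
For every $N$ there is $W$ of size $(1,1)$, depending continuously on the parameters, such that $\tilde\cE,\tilde\cJ\in a^{-N}S^0$ and $W-W_1$ has size $(a^{-\al},1)$.
\end{proposition}

\begin{proof}
The straight tube is an exact solution for every $\tau$, so $\cR(0)$ has size $(1,1)$. Let $W$ have size $(1,1)$ and let $W'$ have size $(\de_1,\de_2)$ with $\de_i\leq1$. We claim that
\begin{equation}\label{gain}
\cR(W+W')-\cR(W)-\cL W'\quad\text{has size}\quad\big(a^{-\al}(\de_1+\de_2),\ \de_1+a^{-\al}\de_2\big)\,.
\end{equation}
In the moving frame, $\nabla\tX\in S^0$ and $V\tX,V^2\tX\in S^1$. The singular term $b\Pi\,d\psi$ belongs to $\cL$. Every term in~\eqref{gain} contains a factor from $W'$, and in addition it contains an $s$-derivative, a factor $\tau$, or another factor from $W$, $W'$ or the curvature. In the first two cases we gain $a^{-\al}$ and the parity is unchanged. In the third case the additional factor is in $S^0(1,1)$ relative to its natural order. The product of two odd factors is even and gives the term $\de_1$ in~\eqref{gain}. Every other product gains $(\ka a)^2\leq a^{-\al}$. This proves the claim.

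Now iterate $W\mapsto W-\cL^{-1}\cR(W)$ starting from $W=0$. The successive residuals have sizes $(1,1)$, $(a^{-\al},1)$, $(a^{-\al},a^{-\al})$, $(a^{-2\al},a^{-\al})$, and so on. We stop after finitely many steps and use~\eqref{Noether}.
\end{proof}

\subsection{The rod equations}

The force and the moment transmitted through a section of the tube are
\[
\bF(s):=\int\mathbf S\,dy\,,\qquad\bM(s):=\int(\tX-\ga)\times\mathbf S\,dy\,,\qquad\mathbf S:=\rho_0\big(V\tX+\tilde\varpi\,\pd_1\tX\times\pd_2\tX\big)\,.
\]

\begin{lemma}\label{L.moment}
There is a constant $A=(A_*+o(1))\,a^{2-\al}$ such that, in the moving frame,
\[
\bM-M\bt-A\,\bt\times\pd_s\bt\in a^{-\al}A\ka\,S^0,\qquad\bF\cdot\bt-T\in A\ka^2S^0,\qquad f\in a^{-\al}\ka\,S^0.
\]
\end{lemma}

\begin{proof}
The straight tube gives $\bF=T\bt$ and $\bM=M\bt$. The correction to $\mathbf S/\rho_0$ is in $S^2(1,1)$, and $\int\rho_0\jr^4dy\approx a^{2-\al}$. Only its even part contributes to $\bF\cdot\bt$, which gives the second estimate. The even part contributes $O(A\ka^2a)$ to $\bM$. By Proposition~\ref{P.approx}, it remains to compute the terms that are linear in the curvature and $W_1$.

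We may take the curvature vector to be $\ka e_1$. The linear part of $\cR(0)$ is then $\tilde\cE=\ka\,dy_1+2\ka y_2\,ds$, $\tilde\cJ=-\ka y_1$. So $v_3=2\ka y_2$, and we must solve~\eqref{sys} with $m=1$ and $(F_r,F_\te,F_0)=\ka(-1,-\I,r)$, plus the force. The solvability condition gives $f=O(\ka T)$, which proves the third estimate. For $r\geq2$, setting $I_2:=\int_r^a\rho_0r^3dr$,
\[
\Pi=-\ka rS\,,\qquad\xi'=\ka\,\frac{1+r^2-S}r\,,\qquad S:=\frac{\int_r^a\rho_0r(r^2-2)\,dr}{\rho_0r^2}=\frac{I_2}{\rho_0r^2}+O(1)\,.
\]
The first-order moment is parallel to $e_2=\bt\times e_1$, because its other components have zero average in $\te$. The term $\rho_0V\tX$ contributes $O(\ka)$ to it. With $P_0:=\rho_0\varpi_0$, the pressure contributes
\[
-\int\big[y_1\rho_0\Pi\cos\te+P_0\Div_y(y_1v)\big]dy=\pi\int_0^a\rho_0r^2(r\xi-\Pi)\,dr\,,
\]
where we used $P_0'=\rho_0r$. Integrating by parts the term with $\xi$, we obtain
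\[
A=\pi\int_2^a\Big(2rI_2-\frac{I_2^2}{\rho_0r^3}\Big)dr+O(1)=(A_*+o(1))\,a^{2-\al}.\qedhere
\]
\end{proof}

Let $\hat f:=A^{-1}R^3f\int\rho_0\chi_0y_1^2\,dy$, regarded as a complex function of $\vp$, and define
\[
\mathsf L_\Om h:=-h_1'''-h_1'-\Om(h_2''+h_2)+\I\,(\Om h_1''-h_2'''-h_2')\,.
\]
We say that a function $F(\vp)$ is \emph{negligible} if $|\bar F|+\ep^{-1}\|F-\bar F\|_*\to0$ as $\iota\to\infty$, uniformly on $\cP$.

\begin{proposition}\label{P.rod}
There is a real constant $\mathsf T_0$ such that $\hat f-\mathsf T_0\mathsf k-\ep\,\mathsf L_\Om h$ is negligible. For large $\iota$ we have $|\mathsf T_0-\hat T|\leq C_2$, where $C_2$ does not depend on $C_1$.
\end{proposition}

\begin{proof}
The field $(1+\la)V$ is divergence-free. By Piola's identity, the divergence of $\rho_0[(1+\la)V\tX\otimes V+\tilde\varpi\operatorname{cof}\nabla\tX]$ is $\rho_0\Lambda\,\tX_\te\times\tX_s$, up to multiples of $\tilde\cE$ and $\tilde\cJ$. This tensor has no flux through $\pd\cD$. We integrate this identity, and its cross product with $\tX$, over a section. On the support of $\chi_0$ we have $\Lambda\,\tX_\te\times\tX_s=\chi_0(y\cdot f)\,y$ modulo $a^{-\al}\ka^2S^0$.

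Measure $\bF$ in units of $A/R^2$ and $\bM$ in units of $A/R$, and let primes denote $\pd_\vp$. Since $A\approx R$ and $MR/A=\Om+o(1)$, we get
\[
\bF'=\hat f_1e_1+\hat f_2e_2\,,\qquad\bM'+\bt\times\bF=0\,,\qquad\bM=\Om\,\bt+\bt\times\bt'\,.
\]
The errors are in $o(1)S^0$, so they are negligible together with their first two derivatives. As $\hat\tau=O(\ep^2)$, the last two equations show that the normal part of $\bF$ is $\I\Om\mathsf k-\mathsf k'$, up to an error that is negligible together with its derivative. The tangential part of the first equation then gives
\[
\bF\cdot\bt=\mathsf T_0-\tfrac12(|\mathsf k|^2-1)
\]
up to a negligible error, with $\mathsf T_0=(1+o(1))\hat T+O(1)$ by Lemma~\ref{L.moment}. Its normal part gives
\[
\hat f=\I\Om\mathsf k'-\mathsf k''+\big(\mathsf T_0-\tfrac12(|\mathsf k|^2-1)\big)\mathsf k
\]
in the same sense. Now insert~\eqref{k}.
\end{proof}

\subsection{Straightening the reference field}\label{SS.U1}

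The diffeomorphism
\[
\Psi(r,\te,s):=\big(r,\ \te+\pd_s^{-1}((1-\tau)\la-\mu),\ s+\pd_s^{-1}\la\big)
\]
maps $V$ to $D$, has Jacobian $1+\la$ and commutes with the rotations in $\te$. Since $\la$ and $\mu$ have zero mean, they are $O(\ep\ka^2\jr^2)$. Hence
\begin{equation}\label{Psi}
\nabla\Psi-\mathrm{Id}=O(\ep\ka\jr^2)\,,\qquad\text{where }\ \ep\ka a^2\approx a^{\al-1/2}.
\end{equation}
We define $U_1=(X_1,\varpi_1,f^1)$ by truncating the Fourier series in $t$ of $(\tX,\tilde\varpi)\circ\Psi^{-1}$ at degree $\iota/2$, and that of $f$ at the frequency $n_1$. Each $s$-derivative gains a factor $1/a$, so the first truncation error is smaller than any power of $1/a$. The second one is $O(a^{-\al N_1})$, with all its derivatives.

The derivatives of $X_1$ and $\varpi_1$ are bounded by powers of $a$ when the angles range over a complex strip of width $a^{-3}$. The curve $\ga$, its frame and $f^1$ are holomorphic for $|\operatorname{Im}\vp|<1/n_1$, so $\Phi_{f^1}$ is holomorphic in a complex neighborhood of unit size of the core region, and $E(U_1)$ obeys similar bounds. By Proposition~\ref{P.approx} and the three-lines theorem, we reach the following conclusion. \emph{Given $N$, we can choose $N_1$ and $W$ so that the $C^N$ norm of $E(U_1)$ is at most $a^{-2N}$ in the strip of half that width.}

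\section{The linearized equation}\label{S.linear}

In this section we show that, up to terms that contain the residual, the linearization of~\eqref{forced} depends on the displacement only through $w$ and $\nu$. We then prove that the associated form is coercive at $U_1$.

\subsection{Structure of the linearization}

Let $U=(X,\varpi,f)$ with $X$ an immersion, and let $\rho$ be any weight. We set
\[
g:=dX\cdot dX\,,\qquad\om:=d(DX\cdot dX)\,,\qquad\Theta:=b\varpi-\Lambda\,.
\]
Then $\cE=D(DX\cdot dX)+d(\varpi-\frac12|DX|^2)+\Theta\,d\psi$. Consequently $\cE_T$ has zero mean, and
\begin{equation}\label{Dom}
D\om=d\cE+d\psi\wedge d\Theta\,.
\end{equation}
Let $F_1(\psi)\,d\te+F_2(\psi)\,ds$ be the tangential part of the mean of $DX\cdot dX$. In this section primes on functions denote $\pd_\psi$. By~\eqref{Dom},
\begin{equation}\label{Clebsch}
\om=d\psi\wedge\sfs+D^{-1}d\cE\,,\qquad\sfs:=dD^{-1}(\Theta-\bar\Theta)+F_1'\,d\te+F_2'\,ds\,.
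\end{equation}
For $r>0$ we also define a normal vector $\sn$, a tangential field $B$ and a function $e_0$ by
\[
\sn:=\frac{X_\te\times X_s}{|X_\te\times X_s|^2}\,,\qquad X_\psi=(1+\cJ)\,\sn+B(X)\,,\qquad e_0:=\sn\cdot D^2X\,.
\]

Near the boundary we cannot afford to differentiate the residual in $\psi$, so we parametrize the variations differently there. Let $\chi(\psi)$ be a cutoff equal to $0$ for $r\leq3$ and to $1$ for $r\geq4$. Given a vector field $\eta$, let $\eta_1:=(1-\chi)\eta$, and let $\zeta$ be the tangential field $\chi(\eta_T+\nu B)$ minus its mean. Given also a function $\Xi$ and a force $\dot f$, we define $\dot U=(\dot X,\dot\varpi,\dot f)$ by
\begin{equation}\label{Udot}
\dot X:=(\eta_1+\zeta)(X)+\chi\nu\,\sn\,,\qquad\dot\varpi:=\Xi+(\eta_1+\zeta)(\varpi)+\big((1-\chi)\Theta-\chi e_0\big)\nu\,.
\end{equation}

We need coefficients $(\sG,\sa,\sa^*,\se)$, consisting of a bilinear form, two $1$-forms and a function. They are $1-\chi$ times the coefficients
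\begin{equation}\label{coef1}
\sG=g\,,\qquad\sa=\sa^*=\sfs\,,\qquad\se=b'\varpi-b\Theta-\bar\Theta'-\chi_0'\Phi_f(X)\,,
\end{equation}
plus $\chi$ times the coefficients defined by
\begin{equation}\label{coef2}
\begin{aligned}
\sG w+\nu\sa&=g\,w^\circ+D(\nu\sn)\cdot dX-\nu\,\sn\cdot dDX\,,\\
\sa^*(w)+\se\nu&=\om(\pd_\psi,w^\circ)+be_0\nu\,.
\end{aligned}
\end{equation}
Here $w^\circ:=w_T+D(\nu B)$, and $D\nu$ is to be read as $d\psi(w)$.

\begin{lemma}\label{L.structure}
The derivative of $E$ at $U$ in the direction $\dot U$ is
\begin{align}
\dot\cE&=D(\sG w+\nu\sa)-\big(\sa^*(w)+\se\nu+\chi_0\Phi_{\dot f}(X)\big)d\psi+\rho^{-1}d(\rho\,\Xi)+\mathrm{Err}\,,\label{lin}\\
\dot\cJ&=\Div\eta+\Div\big(\cJ(\eta_1+\zeta)\big)\,,\notag
\end{align}
where
\[
\mathrm{Err}:=d\big(\cE(\eta_1+\zeta)\big)+D\big(i_{\eta_1}D^{-1}d\cE+i_\zeta D^{-1}(d\cE)_T\big)-d\cE(\pd_\psi,\zeta)\,d\psi\,.
\]
\end{lemma}

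\begin{proof}
For any variation, the product rule gives
\[
\dot\cE=D\big(D\dot X\cdot dX-\dot X\cdot dDX\big)+d\big(\dot\varpi+\dot X\cdot D^2X\big)+\dot\Theta\,d\psi\,.
\]
The contributions of $\Xi$ and $\dot f$ are clear. Since $\Lambda=0$ on the support of $\chi$, the variation $(\chi\nu\sn,-\chi e_0\nu)$ produces exactly the terms of~\eqref{coef2} that do not involve $w^\circ$.

For a variation $\dot X=\eta(X)$, $\dot\varpi=\eta(\varpi)+\Theta\nu$, the same formula becomes
\[
\dot\cE=D(gw+i_\eta\om)+d(\cE(\eta))+\big[\eta(\Theta)+(b\Theta-b'\varpi+\chi_0'\Phi_f(X))\,\nu\big]d\psi\,.
\]
We apply this first to $\eta_1$. We substitute~\eqref{Clebsch} and use
\begin{equation}\label{Di}
D\big(i_\eta(d\psi\wedge\sfs)\big)=D(\nu\sfs)-\big[\sfs(w)+\eta(\Theta-\bar\Theta)\big]d\psi\,,
\end{equation}
which gives~\eqref{coef1}. Next we apply it to $\zeta$, for which $D\zeta=\chi w^\circ$. We have $i_\zeta\om=i_\zeta\om_T-\om(\pd_\psi,\zeta)\,d\psi$ and $\om_T=D^{-1}(d\cE)_T$. By~\eqref{Dom} the term $\zeta(\Theta)\,d\psi$ cancels, and we are left with
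\begin{equation}\label{tang}
\dot\cE=D(g\,D\zeta)-\om(\pd_\psi,D\zeta)\,d\psi+\mathrm{Err}\,.
\end{equation}
Finally, $\dot\cJ$ is the divergence of $(1+\cJ)(\nabla X)^{-1}\dot X=(1+\cJ)(\eta_1+\zeta)+\chi\nu(\pd_\psi-B)$, and the mean of a tangential field is divergence-free.
\end{proof}

\subsection{Coercivity in a curved tube}

With $L_j\eta:=\int\rho\chi_0\Phi_{f_j}(X)\,\nu$, the bilinear form associated with~\eqref{lin} is
\[
\cB_U(\eta,\tilde\eta):=\int_{\cD}\rho\,\big[(\sG w+\nu\sa)(\tilde w)+(\sa^*(w)+\se\nu)\,\tilde\nu\big]+\sum_jL_j\eta\,L_j\tilde\eta\,.
\]
Its only singular term on the axis is $(1-\chi)F_1'\,[\nu\,d\te(\tilde w)+\tilde\nu\,d\te(w)]$, which is bounded on $\cH$ by Lemma~\ref{L.axis}. We write $\cB_U(\eta)$ for the real part of $\cB_U(\eta,\tilde\eta)$ when $\tilde\eta$ is the complex conjugate of $\eta$.

\begin{proposition}\label{P.coercive}
With the weight $\rho_0$, we have $\cB_{U_1}(\eta)\geq a^{-3}\|\eta\|^2$ on $\cH$.
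\end{proposition}

\begin{proof}
For the straight tube $\varpi_0'+b\varpi_0=1$, $\om=2\,d\psi\wedge d\vt$, $B=0$ and $e_0=-1$. Both~\eqref{coef1} and~\eqref{coef2} then give $\sG=g$, $\sa=\sa^*=2\,d\vt$ and $\se=-b$, which are the coefficients of $\cB_0$.

We claim that for $U_1$ the quantities $\sG$, $\jr\sa$, $\jr\sa^*$ and $\se/b$ differ from these values by an odd term $O(\ka\jr)$ and an even term $O(\ep\ka\jr^2)$. For the singular term this refers to the $C^1$ norm of $F_1'$.

In~\eqref{coef2} these quantities are smooth functions of $1/\be$ and of the polar components of $\nabla X$, $\nabla DX$ and $D^2X/r$ in the moving frame. The claim then follows from Proposition~\ref{P.approx} and~\eqref{Psi}. The same argument applies to~\eqref{coef1}, which is only used for $r\leq4$, once we control $D^{-1}(\Theta-\bar\Theta)$. On the modes $m\neq0$, the operator $D^{-1}$ is given by an asymptotic series in $\pd_s/m$ and does not change the size. On the modes $m=0$ it is $\pd_s^{-1}=O(R)$, and it acts on a function of size $O(\ep\ka^2)$. This proves the claim.

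An odd coefficient does not couple $\eta^\flat$ with itself. The first part of $\cB_{U_1}(\eta)$ thus differs from $\cB_0(\eta)$ by at most
\[
C\ep\ka a^2\,\|\eta\|_\flat^2+C\ka a\,\|\eta\|_\flat\|\eta^\sharp\|\lesssim a^{\al-1/2}\big(\|\eta^\sharp\|^2+\|\eta^\flat\|_\flat^2\big)\,.
\]
For $f$ in the span of the $f_j$, the $L^2$ norm of $\chi_0(\Phi_f(X_1)-y\cdot f)$ is $O(\ka)\|f\|_{L^2}$. Hence $\sum|L_j\eta|^2\geq\frac12\sum|L_j^0\eta|^2-C\ka^2a^2\|\eta\|_\flat^2$. As $\al-\frac12<-9\al$, Proposition~\ref{P.straight} absorbs these errors, and $\|\eta\|\leq a\|\eta\|_\flat$.
\end{proof}

\section{A Nash--Moser theorem with a flat weight}\label{S.NM}

In this section we replace $\rho_0$ by a weight that vanishes to infinite order and solve the forced equation exactly. Only polynomial dependence on $a$ matters from now on. The exponents $C$ and $C_k$ in bounds such as $a^C$ never depend on the accuracy $N$ of Subsection~\ref{SS.U1}, although multiplicative constants may.

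\subsection{The weight and the norms}

Let $\mathsf H$ be a smooth convex function that vanishes on $(-\infty,0]$ and has $\mathsf H''=2$ on $[1,\infty)$. We set
\[
\rho:=\rho_0\,e^{-\mathsf H(\log(\de/x))}\,,\qquad\de:=a_0^{-2N}.
\]
Then $\rho=\rho_0$ for $x\geq\de$, and $\sqrt\rho$ is smooth and flat at $x=0$.

Let $|F|_{k,\si}$ be the supremum of the derivatives of $F$ of order at most $k$ along the fields $ax\nabla_y$, $\pd_\te$ and $\pd_t$, taken over $\cD$ and over all complex translations of $(\te,t)$ with imaginary part smaller than $\si$. These are $C^k$ norms on a manifold with a cylindrical end, so they satisfy the usual product and interpolation inequalities and admit smoothing operators. By averaging, we can take the latter to commute with the translations and the reflection of the angles. If $F$ has boundary value $F_\pd$, we set
\[
|F|'_{k,\si}:=|\chi F_\pd|_{k,\si}+|(F-\chi F_\pd)/x|_{k,\si}\,.
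\]
Up to one derivative and a factor $a^{C_k}$, this is equivalent to $|F|_{k,\si}+|\nabla F|_{k,\si}$, and we smooth its two terms separately. The forces have frequencies $|n|\leq n_1$ and need no smoothing. We put
\[
\|U\|_{k,\si}:=|X|'_{k,\si}+|b\varpi|_{k,\si}+\|f\|_{L^2}\,,\qquad\|E\|_{k,\si}:=|\cE|_{k,\si}+|\chi\cE_T|'_{k,\si}+|\cJ|_{k,\si}\,.
\]
Note that $|b\varpi|_{k,\si}$ controls $|\varpi|'_{k,\si}$, and that $\cE_T$ contains only tangential derivatives. So the map $E$ and its first two derivatives satisfy tame estimates in these norms, with constants $a^{C_k}$.

For $x\leq\frac12$, the operator
\begin{equation}\label{calI}
F\mapsto\frac{\pd_x\rho}{\rho^2}\int_0^x\rho F\,dx=\frac{x\pd_x\rho}\rho\int_0^1\frac{\rho(zx)}{\rho(x)}F(zx)\,dz
\end{equation}
is bounded in each norm $|\cdot|_{k,\si}$, uniformly in $\de$. Indeed, $x\pd_x\log\rho\approx1+\mathsf H'(\log(\de/x))$, the convexity of $\mathsf H$ gives $\rho(zx)/\rho(x)\leq z^{1+\mathsf H'(\log(\de/x))}$, and the derivatives of $\log(\rho(zx)/\rho(x))$ along $x\pd_x$ are $O(1+|\log z|)$.

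We will use the following remark several times. Let $G$ be a tangential bilinear form with positive real part, and let $F$ be a tangential $1$-form. Then there is a unique tangential field $\zeta$ of zero mean such that
\begin{equation}\label{cohom}
D(G\,D\zeta+F)=0\,.
\end{equation}
It is $\zeta=D^{-1}G^{-1}(F_0-F)$, where the translation-invariant form $F_0$ is chosen so that $G^{-1}(F_0-F)$ has zero mean. This formula acts on each torus separately.

\begin{lemma}\label{L.flat}
If $N$ is large, there are $\si_0=a_0^{-C}$ and $U_2=(X_2,\varpi_2,f^1)$ such that, with the weight $\rho$,
\[
\|E(U_2)\|_{0,\si_0}\leq a^{-N},\qquad\|U_2\|_{k,\si_0}\lesssim a^{C_k},\qquad\cB_{U_2}(\eta)\geq a^{-C}\|\eta\|^2.
\]
The map $X_2$ is a bi-Lipschitz embedding with constant $a^C$. The difference $X_2-X_1$ is $O(a^C\de)$, and so is its gradient for $x\geq\sqrt\de$.
\end{lemma}

\begin{proof}
Define $\varpi^*$ by $\rho^{-1}\pd_x(\rho\varpi^*)=\rho_0^{-1}\pd_x(\rho_0\varpi_1)$ and $\varpi^*|_{x=0}=0$. Let $\Delta$ be $\varpi^*-\varpi_1$ multiplied by a cutoff that equals $1$ for $x\leq\frac14$ and vanishes for $x\geq\frac12$. Omitting factors $a^C$, we have $\Delta=O(\min(x,\de^2/x))$ together with its derivatives along $x\pd_x,\pd_\te,\pd_t$, and $b(\varpi_1+\Delta)$ is bounded by~\eqref{calI}. With the weight $\rho$, the residual of $(X_1,\varpi_1+\Delta,f^1)$ is the previous residual plus $(d\Delta)_T+O(\de^2)$. It is small, but the $x$-derivative of its tangential part is only bounded.

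By~\eqref{cohom}, we can solve $D(g_TD\zeta)=-(d\Delta)_T$, and $\zeta$ obeys the same bounds as $\Delta$. We put $X_2:=X_1+\zeta(X_1)$ and $\varpi_2:=\varpi_1+\Delta+\zeta(\varpi_1+\Delta)$. By~\eqref{tang}, this cancels $(d\Delta)_T$. The other terms that are linear in $\zeta$, apart from Err, only affect $\cJ$ and the $d\psi$ component, and contain no $x$-derivative of $\zeta$. The terms in Err and the nonlinear terms are products of at least two small factors, and the norm $\|\cdot\|_{0,\si_0}$ puts at most one $x$-derivative on them. So $\|E(U_2)\|_{0,\si_0}\leq a^{C-2N}$.

By Lemma~\ref{L.knot} and Proposition~\ref{P.approx}, $X_1$ is a bi-Lipschitz embedding. The translation of the angles by $\zeta$ is a bi-Lipschitz map of $\cD$, and $X_2$ differs from the composition of these two maps by $O(a^C\de)$ in the Lipschitz norm.

It remains to prove coercivity. Put $\de_1:=\sqrt\de$. By~\eqref{coef2},
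\[
\sG(w,w)=g\big(w_T+d\psi(w)B,\,w_T+d\psi(w)B\big)+(1+\cJ)\,|\sn|^2\,d\psi(w)^2\geq a^{-C}|w|^2
\]
for real $w$. In the layer $x\leq\de_1$ we also have $\se\geq|b|/2\geq a^{-2}/\de_1$. So there the integrand of $\cB_{U_2}$ is pointwise larger than $a^{-C}\rho(|w|^2+|b||\nu|^2)$.

For $x\geq\de_1$, the weight is $\rho_0$ and the coefficients are those of $U_1$ up to $O(a^C\de)$. The latter are smooth up to the boundary (for $\se$, after division by $b$). We apply Proposition~\ref{P.coercive} to the pullback of $\eta$ under the dilation $y\mapsto\sqrt{1-\de_1}\,y$. Up to an error $O(a^C\de_1)\|\eta\|^2$, this gives the desired lower bound on $\{x\geq\de_1\}$ with $\rho_0$ replaced by $\rho_*(\psi):=\rho_0(\psi/(1-\de_1))$. Now $\rho_0-\rho_*$ is nonnegative and $O(a^C\de_1)$ in $C^1$, and $|\pd_\psi\rho_0|\geq a^{-C}$. The remaining part of the form is therefore at least
\[
a^{-C}\int_{x\geq\de_1}(\rho_0-\rho_*)|w|^2-a^C\de_1\|\eta\|^2.
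\]
Adding the three bounds completes the proof.
\end{proof}

\subsection{An approximate inverse}

We decrease $\si_0$, if necessary, to another power of $1/a_0$, so that complex translations change the coefficients of $\cB_{U_2}$ by much less than its coercivity constant. Let $\si_i:=\frac12(1+2^{-i})\si_0$. We denote by $\Gamma$ any quantity bounded by $C(2^ia)^Ce^{Ci^2}$, and we write $\Gamma_k$ if the constants depend on $k$.

\begin{proposition}\label{P.inverse}
There is an integer $d_0$ with the following property. If $\|U-U_2\|_{d_0,\si_i}\leq a^{-C}$, there is $\dot U$, with $\dot f$ in the span of the $f_j$, such that $E:=E(U)$ satisfies
\begin{gather*}
\|\dot U\|_{0,\si_{i+1}}\leq\Gamma\|E\|_{d_0,\si_i}\,,\qquad\|E+E'(U)\dot U\|_{0,\si_{i+1}}\leq\Gamma\|E\|_{d_0,\si_i}^2\,,\\
\|\dot U\|_{k,\si_{i+1}}\leq\Gamma_k\big(1+\|U\|_{k+d_0,\si_i}\big)\qquad\text{for all }k\,.
\end{gather*}
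\end{proposition}

\begin{proof}
We will solve
\begin{equation}\label{model}
\begin{gathered}
D(\sG w+\nu\sa)-\big(\sa^*(w)+\se\nu+\chi_0\Phi_{\dot f}(X)\big)d\psi+\rho^{-1}d(\rho\,\Xi)=-\cE\,,\\
\Div\eta=-\cJ\,,
\end{gathered}
\end{equation}
and define $\dot U$ by~\eqref{Udot}. For each $k$ we shrink the strip finitely many times, each time by a fixed small multiple $\si'$ of $\si_i-\si_{i+1}$. Angular derivatives and $D^{-1}$ then cost a power of $2^ia$.

\smallskip\noindent\emph{Step 1: A weighted estimate.} The field $\eta_0:=-y\int_0^1\cJ(zy,s)z\,dz$ has divergence $-\cJ$. Since $\tilde\eta\in\cH$ has zero mean, $\int\rho\,\cE(\tilde\eta)=-\int\rho\,(D^{-1}(\cE-\bar\cE))(\tilde w)$ is a bounded functional on $\cH$. By Lemma~\ref{L.flat} and the Lax--Milgram theorem, there is a unique $\eta\in\eta_0+\cH$ with
\[
\cB_U(\eta,\tilde\eta)=\int\rho\,\cE(\tilde\eta)\qquad\text{for all }\tilde\eta\in\cH\,.
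\]
We put $\dot f:=\sum(L_j\eta)f_j$. The same problem can be solved for every complex translate of $U$, and the solution is bounded and holomorphic in the translation parameter. For real translations it is the translate of $\eta$. Hence the Fourier modes of $\eta$ decay exponentially, and $\eta$ is analytic in the angles with values in $L^2(\rho)$, with norm at most $\Gamma\|E\|$. (Here and below, $\|E\|$ is a norm of fixed low order.)

Testing with compactly supported fields, we find $\Xi$ such that each nonzero Fourier mode of~\eqref{model} holds. Testing with fields that do not vanish on the boundary shows that these modes of $\rho\,\Xi$ tend to zero there. The mean of the tangential part of~\eqref{model} holds because $\cE_T$ has zero mean. The mean of the normal part defines $\rho\,\bar\Xi$ by integration from the boundary, and $|\bar\Xi|\leq\Gamma\|E\|\rho^{-1/2}$ near it, by the Cauchy--Schwarz inequality. The other modes of $\Xi$ are bounded in $L^2(\rho)$ by the tangential part of~\eqref{model}.

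\smallskip\noindent\emph{Step 2: Removal of the weight.} Let $x\leq\frac12$ and $\Sigma:=\Xi-e_0\nu$. By~\eqref{coef2}, the tangential part of~\eqref{model} is
\begin{equation}\label{zeta}
D\big(g_TD\zeta-2\nu\,\sn\cdot(dDX)_T\big)=-(d\Xi)_T-\cE_T\,,
\end{equation}
which expresses $\zeta$ in terms of $Y:=(\nu,\Sigma)$ through~\eqref{cohom}. In the normal part, the singular terms combine as
\[
\rho^{-1}\pd_\psi(\rho\,\Xi)-be_0\nu=\rho^{-1}\pd_\psi(\rho\Sigma)+\pd_\psi(e_0\nu)\,.
\]
Together with $\pd_\psi\nu+\Div(\zeta-\nu B)=-\cJ$, this gives a system
\begin{equation}\label{ODE}
\pd_x\nu=\mathcal K_1Y+F_1\,,\qquad\rho^{-1}\pd_x(\rho\Sigma)=\mathcal K_2Y+F_2\,,\qquad\rho\Sigma|_{x=0}=0\,.
\end{equation}
The functions $F_1,F_2$ are bounded by $\Gamma\|E\|$. The operators $\mathcal K_1,\mathcal K_2$ act on each torus. They are finite sums of compositions of Fourier multipliers of polynomial growth and multiplications by analytic functions that are bounded by $a^C$ uniformly in $x$.

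We integrate the first equation from the interior and the second one from $x=0$. As $\rho$ increases with $x$, Step~1 yields the following bound for the Fourier coefficients, indexed here by $n\in\ZZ^2$:
\begin{equation}\label{Yn}
|Y_n(x)|\leq\Gamma\|E\|\,e^{-\si|n|}\rho(x)^{-1/2},\qquad\si:=\si_i-3\si'\,.
\end{equation}
Suppose that $\mathsf W_n\geq1$ is a weight with $\mathsf W_n/\mathsf W_{n'}\leq e^{\si'|n-n'|}$. Then each $\mathcal K_l$ maps sequences bounded by $\mathsf W_ne^{-\si|n|}$ to sequences bounded by $K(1+|n|)^{d_1}\mathsf W_ne^{-\si|n|}$, where $d_1$ is a fixed integer and $K\leq(2^ia)^C$. We take
\[
\mathsf W_n:=\rho(x_n)^{-1/2},\qquad x_n:=(|n|+n_2)^{-d_1-1},\qquad n_2:=4K+C\si'^{-2}.
\]
This weight is admissible because $x\pd_x\log\rho\lesssim1+\log(1/x)$. For $\varsigma>0$ the number
\[
\mathsf m:=\sup_{n,x}\frac{e^{\si|n|}|Y_n(x)|}{\mathsf W_n\,(1+\varsigma\rho(x)^{-1/2})}
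\]
is finite by~\eqref{Yn}, and the quotient is at most $\Gamma\|E\|$ for $x\geq x_n$. For $x\leq x_n$ we integrate the $n$-th mode of the first equation in~\eqref{ODE} from $x_n$, and that of the second one from $0$. Both $\int_x^{x_n}(1+\varsigma\rho^{-1/2})$ and $\rho^{-1}\int_0^x\rho\,(1+\varsigma\rho^{-1/2})$ are at most $x_n(1+\varsigma\rho(x)^{-1/2})$, and $K(1+|n|)^{d_1}x_n\leq\frac14$. Hence $\mathsf m\leq\Gamma\|E\|+\mathsf m/2$. Letting $\varsigma\to0$, we get
\[
|Y_n(x)|\leq\Gamma\|E\|\,\mathsf W_0\,e^{-(\si-\si')|n|}\,.
\]
Finally $x_0\geq(2^ia)^{-C}$, so $\log(\de/x_0)\leq Ci$ if $N$ is large, and $\mathsf W_0\leq\Gamma$. Thus $Y$ is bounded up to the boundary by $\Gamma\|E\|$.

\smallskip\noindent\emph{Step 3: Derivatives away from the axis.} By~\eqref{ODE} and~\eqref{calI}, a bound for $Y$ in $|\cdot|_k$ gives bounds for $\pd_x\nu$, $b\Sigma$ and $\pd_x\Sigma$ in $|\cdot|_k$ on a smaller strip, and hence for $Y$ in $|\cdot|_{k+1}$. The coefficients of~\eqref{zeta}, as well as $\sn$ and $e_0$, contain only tangential derivatives of $X$. So we obtain bounds for $\nu$, $\Xi$ and $\zeta$ in $|\cdot|'_k$. In this region $\dot X=\zeta(X)+\nu\sn$ and $\dot\varpi=\Sigma+\zeta(\varpi)$, so this controls $\dot U$. For $r\geq1$ and $x\geq\frac14$, the system~\eqref{model} reduces in the same way to a first-order system for $(\nu,\Xi)$, now with regular coefficients, and the same induction applies.

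\smallskip\noindent\emph{Step 4: Derivatives near the axis.} Let $r<3$. The form $d\psi\wedge\sfs$ is the flux form of a divergence-free field that is a combination of $\pd_\te$ and $\pd_s$ with smooth coefficients. Hence $d\,i_\eta(d\psi\wedge\sfs)$ only involves $\eta$, its angular derivatives and $\Div\eta$. Likewise, $dF\wedge d\psi$ only involves angular derivatives of $F$. We apply $d$ to~\eqref{model} and use~\eqref{Di}. It follows that an $H^j$ bound for $(\eta,\Xi)$ gives, on a smaller strip, an $H^j$ bound for the field $Z$ obtained by subtracting from $\curl(gw)$ its mean.

Let $\phi$ be a radial cutoff. The mean is an orthogonal projection for the product $\langle\phi^2\nabla^j\cdot,\nabla^j\cdot\rangle$, and $w$ has zero mean, so
\[
\langle\phi^2\nabla^j\curl(gw),\nabla^j\curl w\rangle=\langle\phi^2\nabla^jZ,\nabla^j\curl w\rangle\,.
\]
We integrate by parts on the left, using $\curl\curl=\nabla\Div-\Delta$ and $\Div w=-D\cJ$. Since $\Real g>0$, this bounds $\phi\nabla^{j+1}w$ in $L^2$. The computation is justified by first mollifying with a radial kernel, which commutes with the mean. Thus $\eta=\bar\eta_0+D^{-1}w\in H^{j+1}$, and $\Xi\in H^{j+1}$ by~\eqref{model}. Induction and the Sobolev inequality give $C^k$ bounds.

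\smallskip
In Steps 3 and 4 we estimate products by $\|FG\|_j\lesssim|F|_0\|G\|_j+|F|_j\|G\|_0$, where $F$ is a coefficient. Each step then adds a term that is linear in the highest norm of $U$, which gives the first and third estimates of the statement. By Lemma~\ref{L.structure}, $E+E'(U)\dot U=(\mathrm{Err},\Div(\cJ(\eta_1+\zeta)))$. Near the boundary, the tangential part of Err and the second component contain no $\psi$-derivatives, and the normal part of Err contains at most one, which falls on $\zeta$ or $\cE_T$. This gives the second estimate.
\end{proof}

\subsection{The iteration}

\begin{theorem}\label{T.NM}
Given $N'$, let $N$ and then $\iota$ be large enough. For every point of $\cP$ there is a symmetric real solution $U=(X,\varpi,f)$ of $E(U)=0$, with the weight $\rho$, such that $\|U\|_{k,\si_0/2}<\infty$ for all $k$ and
\[
\|U-U_2\|_{d_0,\si_0/2}\leq a^{-N'}.
\]
The function $f-f^1$ has frequencies $|n|\leq n_0$, and $f$ depends continuously on the parameters.
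\end{theorem}

\begin{proof}
Let $\la_i:=\la_0^{(3/2)^i}$, and let $\mathsf S_i$ be the smoothing operator at frequency $\la_i$. We set $U^0:=U_2$ and $U^{i+1}:=U^i+\mathsf S_i\dot U^i$, where $\dot U^i$ is given by Proposition~\ref{P.inverse}. We write $E^i:=E(U^i)$, omit the strips from the notation, and enlarge $d_0$ so that it also bounds the loss in the tame estimates for $E$.

Fix a large integer $K$, depending only on $d_0$. Take $\la_0:=a_0^{C'}$, with $C'$ so large that $\Gamma_K\leq\la_i$ for all $i$ and $\|U_2\|_K\leq\la_0$, and take $N>40C'$. We claim that
\[
\|E^i\|_0\leq\la_i^{-40},\qquad1+\|U^i\|_K\leq\la_i^{2d_0+4}.
\]
This holds for $i=0$. If it holds for $i$, then $E^i$ and $\dot U^i$ are bounded by $\la_i^{2d_0+5}$ in the norm of order $K-d_0$. For large $K$, interpolation and Proposition~\ref{P.inverse} give successively
\[
\|E^i\|_{d_0}\leq\la_i^{-36},\quad\|\dot U^i\|_0\leq\la_i^{-35},\quad\|\dot U^i\|_{d_0}\leq\la_i^{-32},\quad\|(1-\mathsf S_i)\dot U^i\|_{d_0}\leq\la_i^{-64}.
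\]
By Taylor's formula, $\|E^{i+1}\|_0\lesssim\la_i^{-63}$, which is less than $\la_{i+1}^{-40}$. Also, $1+\|U^{i+1}\|_K\leq\la_i^{d_0+2}(1+\|U^i\|_K)\leq\la_{i+1}^{2d_0+4}$. The iterates remain within $C\la_0^{-32}$ of $U_2$ in the norm of order $d_0$, so the proposition applies at every step if $C'$ is large. This proves the claim.

For any other $k$ we have $\Gamma_k\leq\la_i$ for large $i$, so $\|U^i\|_k\leq C(k,a)\la_i^{2d_0+4}$. By interpolation, the iteration converges in every norm.

Finally, identify the domains $\cD$ for different parameters by rescaling $y$ and $s$. The weights are then comparable, so the space $\cH$ is fixed. Along a convergent sequence of parameters, suppose that $U^i$ converges locally with all its derivatives. The coefficients in Step~1 are uniformly bounded, so the Lax--Milgram solutions converge in $\cH$, and the uniform estimates show that $U^{i+1}$ converges in the same sense as $U^i$. As the iteration converges uniformly on $\cP$, the force is continuous.
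\end{proof}

\section{Proof of the main theorem}\label{S.main}

We first choose the parameters so that the force vanishes. Let $U$ be the solution of Theorem~\ref{T.NM} with $N'$ large, and let $\hat f$ now denote its normalized force. It differs from the function of Proposition~\ref{P.rod}, truncated at the frequency $n_1$, by a term of size $a^{C-N'}$ with frequencies $|n|\leq n_0$. This term is negligible, because the weight in $\|\cdot\|_*$ is at most $2^{N_1}$ on these frequencies. By symmetry, the frequencies of $\hat f$ belong to $n_*\ZZ$, its real part is even and its imaginary part is odd.

Let $G_0\in\RR$ be the mean of $\hat f$, and let $G_1$ be the projection of $\ep^{-1}(\hat f-G_0\mathsf k)$ on the frequencies $0<|n|\leq n_1$. These are continuous functions on $\cP$, and $f=0$ if both vanish. By Proposition~\ref{P.rod} and~\eqref{k},
\begin{equation}\label{G}
|G_0-\hat T|\leq C_2+1\,,\qquad\|G_1-\mathsf L_\Om h\|_*=o(1)\,.
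\end{equation}

For $h=(A_n\sin n\vp,B_n\cos n\vp)$ we have
\[
\mathsf L_\Om h=(n^2-1)(nA_n+\Om B_n)\cos n\vp-\I n\big(\Om nA_n+(n^2-1)B_n\big)\sin n\vp\,.
\]
The determinant of this system is, up to sign, $n^2(n^2-1)(n^2-1-\Om^2)$. So $\mathsf L_{\Om_*}h_*=0$, and for $n\geq2n_*$ the operator $\mathsf L_{\Om_*}$ is invertible with inverse $O(n^{-3})$. Put $z:=(\Om-\Om_*,h-h_*)$. Then
\[
\mathsf L_\Om h=\mathcal Az+O(\de_0^2)\,,\qquad\mathcal Az:=\mathsf L_{\Om_*}(h-h_*)+(\Om-\Om_*)\,\pd_\Om\mathsf L_\Om h_*\,.
\]
On the frequency $n_*$, the coefficient $B_n$ is fixed. Up to nonzero factors, $\mathcal A$ maps the increments $(A',\Om')$ of $(A_n,\Om)$ to $(n_*A'+\Om',\ n_*A'-\Om')$. Hence $\mathcal A$ is an isomorphism onto the space that contains $G_1$, and its inverse is bounded independently of $\iota$ and $N_1$.

We fix $\de_0$ small and $C_1:=C_2+1$. By~\eqref{G}, for large $\iota$ the map
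\[
(\hat T,z)\mapsto\big(\hat T-G_0,\ z-\mathcal A^{-1}G_1\big)
\]
sends $\cP$ into itself. By Brouwer's theorem it has a fixed point, at which $f=0$ and $(X,\varpi)$ solves~\eqref{Lagr}.

By Lemma~\ref{L.flat}, $X$ is a bi-Lipschitz embedding if $N'$ is large. It is smooth in $\cD$ and analytic on each torus, including $\pd\cD$. The derivatives of $X$, $X^{-1}$ and $\varpi$ grow at most like powers of $1/x$, and $x$ is comparable to the distance to the boundary of $X(\cD)$. Since $\sqrt\rho$ is flat, the fields~\eqref{uP} extend by zero to a $C^\infty$ solution of~\eqref{Euler} in $\RR^3$. The bounds for $v$ show that the boundary of $X(\cD)$ is a graph over $\pd\cT_a(\ga)$ of height $o(a)$. By Lemma~\ref{L.knot}, $a$ is an arbitrarily small fraction of the normal injectivity radius.

The Bernoulli function pulls back to $\rho(\varpi+\frac12|DX|^2)$. It is invariant under $D$, so it is a function of $\psi$. Taking the mean of the $d\psi$ component of~\eqref{Lagr}, we find
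\[
\rho^{-1}\pd_\psi\mathsf B=\tfrac12\,b\,\overline{|DX|^2}+\pd_\psi\overline{|DX|^2}\,.
\]
We have $\overline{|DX|^2}=(1+o(1))(1+r^2)$. Its $\psi$-derivative is $2+o(1)$ for $x\geq\sqrt\de$, so there the right side is negative by~\eqref{beta}. For $x\leq\sqrt\de$ that derivative is $O(a^C)$ and the first term dominates. Thus $\nabla\mathsf B=u\times\curl u$ vanishes in $X(\cD)$ only on the image of the axis. This proves (i) and (ii), and (iii) holds by construction. Together with a reflection, this proves the theorem for all torus knots.

A sum of solutions with disjoint supports is again a solution. By Lemma~\ref{L.knot}, $d$ rotated copies of our solution realize the $(dp,dq)$ torus link. Since the two indices of a torus link can be exchanged, and we can apply a reflection, only the $(d,d)$ links remain. These are formed by round circles, namely the stereographic images of $d$ Hopf fibers. We place along each circle a rescaled copy of the solution with $(p,q)=(1,2)$, whose core is $C^1$ close to a circle. Taking the circles to be congruent, all the tubes have the same thickness. The theorem follows.

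\section{A comment about plasma equilibria}\label{S.MHD}

Let $(u,P)$ be one of the solutions of Theorem~\ref{T.main}, and let $p_0>\max\mathsf B$. The magnetic field $\mathbf B:=u$ and the plasma pressure $\mathsf p:=p_0-\mathsf B$ satisfy
\[
\curl\mathbf B\times\mathbf B=\nabla\mathsf p\,,\qquad\Div\mathbf B=0
\]
in $\RR^3$. We thus obtain smooth knotted magnetohydrostatic equilibria with nested pressure surfaces that need no wall, no external coils and no current sheets. The field and the current vanish outside the knotted tubes. The virial theorem is not violated, because the pressure inside the tubes is lower than the ambient pressure $p_0$.

\end{document}
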